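# The Eyring–Kramers law for irreversible and periodically forced diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of the transition time over a hyperbolic saddle, with the sharp prefactor, for small-noise elliptic diffusions in any dimension. The drift may be autonomous or time-periodic. We assume no gradient structure, no knowledge of the invariant measure, no smoothness of the quasipotential, and no uniqueness or nondegeneracy of the optimal path. The rate has relative error $O(\varepsilon)$, locally uniformly in the forcing frequency, down to frequency zero. As consequences we prove the Bouchet–Reygner formula, obtain the $\sqrt\varepsilon$ prefactor predicted for nonadiabatic forcing, and show that the adiabatic rates used in the theory of stochastic resonance are valid for frequencies $\omega\ll\varepsilon$ and in general no further.

## 1. Introduction

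Let $\mathbb T=\mathbb R/\mathbb Z$ and consider, in $\mathbb R^d$,
$$dX_t=b(\theta+\omega t,X_t)\,dt+\sqrt{2\varepsilon}\,\sigma(\theta+\omega t,X_t)\,dB_t,\qquad \theta\in\mathbb T,\ \omega\ge0. \tag{1}$$
The theories of metastability and stochastic resonance replace (1) by a Markov chain that jumps between attractors. The basic problem is to find the jump rates and to prove that they give the law of the transition time.

**Known results without forcing.** Freidlin–Wentzell theory [FW] gives the exponential order of the rate. The prefactor was proved for gradient drifts in [BEGK, HKN], and for irreversible diffusions with an explicit invariant measure in [LMS, LaS, LM, LS, BLM, LMN1].

For general drifts, Bouchet and Reygner [BR] derived a formula by formal arguments, following planar work of Maier and Stein [MS]. They assume that the quasipotential is smooth and has a nondegenerate Hessian at the saddle. Even the case $b=-\nabla U+l$, with $l\cdot\nabla U=0$ and $\operatorname{div}l\ne0$, is left open in [LM]. The closest rigorous result I know of is [LMN2]. It assumes such a smooth decomposition and a noncharacteristic boundary, so the exit does not cross a saddle.

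**Known results with forcing.** Herrmann and Imkeller [HI], and [HIP] in higher dimension, treat $\omega=e^{-\mu/\varepsilon}$ on the logarithmic scale. Berglund and Gentz [BG] describe the phase of passage through an unstable periodic orbit in the plane, with the rate known on the logarithmic scale. Berglund [B] obtains the prefactor for $d=1$ and exponentially small $\omega$, with an auxiliary noise on the phase. He conjectures that his formula holds for $\omega\ll\varepsilon$. At fixed frequency there are formal derivations [LRH, DR].

**What is new.** Theorem 1 gives the sharp rate for general drifts in all these regimes. Theorems 2–4 evaluate it.

The main obstacle is that the quasipotential, and with it the density of the process, can be singular at the saddle. We never estimate the density there. We estimate the committor instead, whose phase is always smooth at the saddle. We transport that estimate back along the optimal paths, and pair it with the density close to the attractor, where a total variation bound suffices.

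Several ingredients have precedents. The error-function ansatz goes back to Kramers and is used to all orders in [BLM]. For expansions of densities near an attractor see [D, Mi]. For regularity and expansions along extremals see [DD, FJ]. Expressing a rate through the committor is the idea of [BEGK].

## 2. Setting and results

The coefficients $b,\sigma$ are smooth and $a=\sigma\sigma^\top$ is positive definite. Write $z=(\theta,\omega)$ and $z_t=(\theta+\omega t,\omega)$. On functions of $(z,x)$ put $\partial_t=\omega\partial_\theta$. The symbol $\nabla$ acts on $x$ only. Set $|p|_a^2=p\cdot ap$ and
$$L=\partial_t+b\cdot\nabla+\varepsilon\, a:\nabla^2,\qquad H(p)=b\cdot p+|p|_a^2,\qquad S(\varphi)=\frac14\int|\dot\varphi_t-b(z_t,\varphi_t)|^2_{a^{-1}}dt .$$
A *solution* means a solution of $\dot x=b(z_t,x)$.

Let $\mathcal D\subset\mathbb T\times\mathbb R^d$ be bounded and open, with smooth boundary transverse to the fibres $\{\theta\}\times\mathbb R^d$. Let $\tau$ be the exit time from $\mathcal D$. We often suppress the phase and write, for instance, $X_t\in\mathcal D$.

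Fix $\omega_0\ge0$. The following hypotheses concern only $\omega=\omega_0$.

**(H1)** There are smooth maps $\gamma,s_1,\dots,s_k:\mathbb T\to\mathbb R^d$ with disjoint invariant graphs in $\mathcal D$. They are periodic orbits if $\omega_0>0$ and families of equilibria if $\omega_0=0$. The attractor $\gamma$ is linearly asymptotically stable. Each saddle $s_j$ is hyperbolic with one unstable direction.

**(H2)** The unstable manifold of each saddle has two branches. Solutions on one of them, the *inner* branch, stay in $\mathcal D$ and converge to $\gamma$. Apart from these, $\gamma$ and the $s_j$, no solution stays in $\overline{\mathcal D}$ for all $t\in\mathbb R$.

Let $\Delta(z)$ be the infimum of $S$ over paths in $\overline{\mathcal D}$ that are asymptotic to $\gamma$ at $-\infty$ and to a saddle at $+\infty$. Minimizers are called *instantons*. Note that $\Delta(z_t)=\Delta(z)$.

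**(H3)** Every path $(-\infty,T]\to\overline{\mathcal D}$ from $\gamma$ to $\partial\mathcal D$ has action strictly greater than $\Delta(z)$.

Thus the cheapest way out passes through a saddle, which takes infinite time.

**The bistable case.** Suppose that $a$ is bounded and $x\cdot b\le-c|x|$ for large $|x|$. Suppose also that the only bounded entire solutions are two hyperbolic attractors $\gamma,\gamma'$, one saddle $s$, and its two branches, which lead to $\gamma$ and $\gamma'$. Let $\mathcal D$ be a large ball minus a small closed ball around $\gamma'$.

Then (H1) and (H2) are clear. Reaching the large sphere is arbitrarily costly. A path to the small ball must meet the stable manifold of $s$, which costs at least $\Delta$, and then leave it, which costs more. So (H3) holds, and $\tau$ is the transition time, up to the exponentially unlikely exit through the large sphere.

### The rate

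Lemma 1 constructs smooth functions $V$ near $\gamma$ and $W$ near the saddles, for $\omega$ near $\omega_0$, with
$$\partial_tV+H(\nabla V)=0,\qquad -\partial_tW+H(-\nabla W)=0. \tag{2}$$
Here $V\asymp|x-\gamma|^2$, and $W=\ell^2/2$, where $\ell$ is a defining function of the stable manifold of the saddle. Lemma 6 shows that both continue smoothly along every instanton. Put
$$b^+=b+2a\nabla V,\qquad b^-=b-2a\nabla W,\qquad F=\operatorname{div}b+a:\nabla^2V+2(\operatorname{div}a)\cdot\nabla V .$$
With $x_t^\pm$ the trajectory of $b^\pm$ through $(z,x)$, define
$$\alpha(z,x)=\frac{\sqrt{\det\nabla^2V(z,\gamma(z))}}{(2\pi)^{d/2}}\exp\Big(-\int_{-\infty}^0\big[F(z_t,x^+_t)-F(z_t,\gamma(z_t))\big]dt\Big),$$
$$\beta(z,x)=\lim_{T\to\infty}\big(4\pi W(z_T,x_T^-)\big)^{-1/2}\exp\Big(-\int_0^T (a:\nabla^2W)(z_t,x^-_t)\,dt\Big).$$

For small $v>0$ let $\Sigma=\{V=v\}$, with fibres $\Sigma_z$ and surface measure $dA$. Let $\mathcal I$ be the set of points of $\Sigma\cap\{\omega=\omega_0\}$ that lie on instantons. For an open neighbourhood $\mathcal N$ of $\mathcal I$ in $(z,x)$-space, set
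$$r_\varepsilon(z)=\varepsilon^{\frac{1-d}2}\int_{\Sigma_z\cap\mathcal N}\alpha\beta\,\frac{-\nabla V\cdot a\nabla W}{|\nabla V|}\,e^{-(V+W)/\varepsilon}\,dA . \tag{3}$$

Fix a compact set $\mathcal X$ of points $(\theta,x)$ whose forward solutions at frequency $\omega_0$ stay in $\mathcal D$ and converge to $\gamma$. In all four theorems the process starts in $\mathcal X$.

**Theorem 1.** *Assume (H1)–(H3). For $v$ small enough, and then $\mathcal N$ small enough, there are $c>0$ and a neighbourhood $I$ of $\omega_0$ in $[0,\infty)$ such that, as $\varepsilon\to0$,*
$$\mathbb P(\tau>t)=\exp\Big(-(1+O(\varepsilon))\int_0^t r_\varepsilon(z_s)\,ds+O(e^{-c/\varepsilon})\Big),$$
*uniformly in $t\ge0$, $\omega\in I$ and the starting point.*

No relation between $\omega$ and $\varepsilon$ is required. In particular, the probability that $\tau$ falls in any time window agrees, up to $O(\varepsilon)$, with that for the first jump of a Markov chain with rate $r_\varepsilon(z_t)$.

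Along an instanton put $M=\nabla^2(V+W)$. For an autonomous system, call the instanton *nondegenerate* if $M$ has rank $d-1$.

**Theorem 2 (autonomous systems).** *Let the coefficients and the domain be independent of $\theta$, let $\omega=\omega_0=0$, and assume (H1)–(H3). Then $\mathbb E\tau=(1+O(\varepsilon))/r_\varepsilon$.*

*If all instantons are nondegenerate, there are finitely many up to time shift, and $1/\mathbb E\tau=(1+O(\varepsilon))\sum_\varphi K_\varphi\, e^{-\Delta/\varepsilon}$, where*
$$K_\varphi=\frac{\lambda}{2\pi}\lim_{t\to\infty}\sqrt{\frac{\det\nabla^2V(\gamma)}{|\det(\nabla^2V+\ell\,\nabla^2\ell)(\varphi_t)|}}\ \exp\Big(-\int_{-\infty}^tF(\varphi_s)\,ds\Big)\in(0,\infty). \tag{4}$$
*Here $\lambda$ is the unstable eigenvalue of the saddle reached by $\varphi$.*

*If the instanton is unique and $\nabla^2V(\varphi_t)$ tends to an invertible matrix $H_\star$, then it is nondegenerate and*
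$$\mathbb E\tau=(1+O(\varepsilon))\,\frac{2\pi}{\lambda}\sqrt{\frac{|\det H_\star|}{\det\nabla^2V(\gamma)}}\ \exp\Big(\int_{\mathbb R}F(\varphi_t)\,dt\Big)\,e^{\Delta/\varepsilon}. \tag{5}$$

If the quasipotential is smooth near the instanton, it equals $V$ there, by the method of characteristics. So (5) is the Bouchet–Reygner formula. Formula (4) also covers instantons that arrive tangentially to the separatrix [MS], which [BR] excludes.

**Theorem 3 (fixed frequency; analytic systems).** *Assume (H1)–(H3).*

*(a) If $\omega=\omega_0>0$, then $\mathbb E\tau=(1+O(\varepsilon))/\int_{\mathbb T}r_\varepsilon\,d\theta$. If $M$ is invertible on $\mathcal I$, then $\mathcal I$ is finite and*
$$\frac1{\mathbb E\tau}=(1+O(\varepsilon))\,\omega\sqrt\varepsilon\,(2\pi)^{d/2}\sum_{\mathcal I}\frac{\alpha\beta}{\sqrt{\det M}}\ e^{-\Delta/\varepsilon}.$$

*(b) Let $a$ and $b$ be real analytic, with either $\omega=\omega_0>0$ or the setting of Theorem 2. Without any condition on $M$, there are $K>0$, $\nu\in\mathbb Q$ and an integer $n\ge0$ with $\mathbb E\tau\sim K\varepsilon^{\nu}|\log\varepsilon|^{-n}e^{\Delta/\varepsilon}$.*

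Part (a) is the $\sqrt\varepsilon$ law predicted in [LRH].

**Theorem 4 (slow forcing).** *Assume (H1)–(H3) with $\omega_0=0$. Suppose each frozen system has exactly one instanton $\varphi$, normalized by $\varphi_0\in\Sigma$, and that it is nondegenerate. Let $p_t=\nabla V(\varphi_t)$, let $K(\theta)$ be given by (4), and put*
$$r^0_\varepsilon(\theta)=K(\theta)e^{-\Delta(\theta)/\varepsilon},\qquad \bar r^0_\varepsilon=\int_{\mathbb T}r^0_\varepsilon\,d\theta,\qquad \Delta_1(\theta)=-\int_{\mathbb R}t\,\partial_\theta H(\theta,\varphi_t,p_t)\,dt .$$
*Then, for all small $\varepsilon$ and $\omega$,*
$$r_\varepsilon(\theta,\omega)=(1+O(\varepsilon+\omega))\,r_\varepsilon^0(\theta)\exp\Big(-\frac{\omega\Delta_1(\theta)+O(\omega^2)}{\varepsilon}\Big). \tag{6}$$

*(a) If $\bar r^0_\varepsilon\ll\omega\ll\varepsilon$, then $\bar r_\varepsilon^0\,\mathbb E\tau\to1$.*

*(b) If $\omega/\varepsilon\to\kappa\in(0,\infty)$ and $\Delta$ has a unique minimum point $\theta_*$, then $\bar r_\varepsilon^0\,\mathbb E\tau\to e^{\kappa\Delta_1(\theta_*)}$. There are one-dimensional examples with $\Delta_1(\theta_*)\neq0$.*

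*(c) Let $\omega=e^{-\mu/\varepsilon}$ and start at phase $0$. Suppose $\theta_\mu>0$, $\Delta>\mu$ on $[0,\theta_\mu)$, $\Delta(\theta_\mu)=\mu$, and $\varsigma=-\Delta'(\theta_\mu)>0$. Then for every $y\in\mathbb R$,*
$$\mathbb P\Big(\omega\tau>\theta_\mu+\frac\varepsilon\varsigma\Big[\log\frac{\varsigma}{\varepsilon K(\theta_\mu)}+y\Big]\Big)\to\exp(-e^y).$$

Part (a) is the statement conjectured in [B], for the equation without phase noise and in any dimension. Part (b) shows that its range is optimal. Part (c) is the regime of [HI]. The phase of the transition fluctuates on the scale $\varepsilon/|\Delta'(\theta_\mu)|$. So the resonance point of [HI], where the barrier falls fastest, is the point that minimizes these fluctuations.

We do not treat degenerate noise, or optimal exits through invariant sets other than the saddles in (H1).

### Conventions and standard tools

Let $Z=\mathbb T\times I$, where the compact interval $I$ is shrunk finitely many times. Constants are uniform over $Z$. *Negligible* means $O(e^{-c/\varepsilon})$ for some $c>0$. After changing the coefficients far from $\overline{\mathcal D}$, we may assume that they and their derivatives are bounded and that $a$ is uniformly elliptic.

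**(LD)** [FW] On bounded time intervals, $S$ is lower semicontinuous in $(z,\varphi)$, and paths of bounded action are equicontinuous. If $\varepsilon_n\to0$ and the initial points $(z_n,x_n)$ converge, the large deviation upper bound holds with rate $S$. In particular, on bounded intervals $X$ stays within any fixed distance of the solution, up to negligible probability.

**(G)** [Li] If $(\partial_t+\tilde b\cdot\nabla+\varepsilon a:\nabla^2)f=g$ with $\tilde b$ bounded, then $\varepsilon|\nabla f(t,x)|\le C\sup(|f|+\varepsilon|g|)$, where the supremum is over $[t,t+\varepsilon]\times B(x,\varepsilon)$. This is the interior gradient estimate after rescaling space and time by $\varepsilon$.

We also use the parabolic Harnack inequality [Li], and the persistence and stable manifold theorems for normally hyperbolic manifolds [HPS].

## 3. Local constructions

**Lemma 1.** *The graphs $\gamma,s_j$ continue to smooth invariant graphs over $Z$. Near them there are smooth solutions $V,W$ of (2) with the following properties.*

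1. *$V(z,\gamma(z))=0$ is a nondegenerate minimum in $x$. The flow of $b^+$ contracts exponentially to $\gamma$ in backward time.*
2. *The flow of $b^-$ contracts exponentially to $s_j$ in forward time. Moreover $W=\ell^2/2$, where $\ell$ is smooth, $\nabla\ell\ne0$, the set $\{\ell=0\}$ is the local stable manifold for $b$, and*
$$\partial_t\ell+b\cdot\nabla\ell=\ell\,|\nabla\ell|_a^2. \tag{7}$$

*Proof.* The derivative of the base flow $z\mapsto z_t$ grows only linearly. Hence the continued graphs are normally hyperbolic to every order, and they and their stable and unstable manifolds are smooth.

Consider Hamilton's equations $\dot x=b+2ap$, $\dot p=-\nabla_xH$. Along $(\gamma,0)$ or $(s_j,0)$ their linearization is
$$\dot\xi=(Db)\xi+2a\eta,\qquad\dot\eta=-(Db)^\top\eta .$$
It is hyperbolic, with $d$ stable and $d$ unstable directions. Since $\frac d{dt}(\xi\cdot\eta)=2|\eta|_a^2$, a solution of it that decays in one time direction and has $\xi(0)=0$ vanishes identically.

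So the local unstable manifold of $(\gamma,0)$ and the local stable manifold of $(s_j,0)$ are graphs over $x$. Their fibres are Lagrangian, because the flow preserves the symplectic form and contracts their tangent vectors in one time direction. Write them as $p=\nabla V$ and $p=-\nabla W$, with $V=0$ on $\gamma$ and $W=0$ on $s_j$. By invariance the left sides of (2) do not depend on $x$. They vanish on $\gamma$ and $s_j$ respectively, so (2) holds. The contraction statements follow as well.

Along $b^+$ we have $\dot V=|\nabla V|_a^2$, and along $b^-$ we have $\dot W=-|\nabla W|_a^2$. Hence $V,W\ge0$. A kernel vector of $\nabla^2V$ at $\gamma$ would give a solution of $\dot\xi=(Db)\xi$ that decays backward, which is impossible.

The local stable manifold of $s_j$ for $b$ is a hypersurface. With $p=0$ it lies in the Hamiltonian stable manifold, so $W$ and $\nabla W$ vanish on it. Also $\nabla^2W\neq0$ at $s_j$, since otherwise all solutions of $\dot\xi=(Db)\xi$ would decay forward. Taylor's formula gives $W=\ell^2/2$ with $\ell$ as stated. Then (7) follows from (2). ∎

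Choose the sign so that $\ell<0$ on the inner branch. This choice is continuous in $\theta$, since converging to $\gamma$ within $\mathcal D$ and leaving $\overline{\mathcal D}$ are both open conditions.

Completing the square and using (2) gives, wherever $V$ or $W$ is defined,
$$\tfrac14|\dot\varphi-b|^2_{a^{-1}}=\tfrac{d}{dt}V+\tfrac14|\dot\varphi-b^+|^2_{a^{-1}},\qquad \tfrac14|\dot\varphi-b|^2_{a^{-1}}=-\tfrac{d}{dt}W+\tfrac14|\dot\varphi-b^-|^2_{a^{-1}}. \tag{8}$$

Let $\Gamma_u=\{V<u\}$ and $N_\rho=\bigcup_j\{|x-s_j(z)|<\rho\}$. Fix $u,R>0$ so small that $\overline\Gamma_{4u}$ and $\overline N_R$ lie well inside disjoint neighbourhoods in $\mathcal D$ on which Lemma 1 holds. The sets $\Gamma_{u'}$, $u'\le4u$, are forward invariant for $b$, since $\dot V=-|\nabla V|_a^2$ along solutions. For small $R$, (7) gives
$$L(\ell^2)=2\ell^2|\nabla\ell|^2_a+2\varepsilon\big(|\nabla\ell|_a^2+\ell\,a:\nabla^2\ell\big)\ge c\varepsilon\quad\text{on }N_R. \tag{9}$$

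Let $L^*m=-\partial_tm-\operatorname{div}(bm)+\varepsilon\,\partial_{ij}(a_{ij}m)$, and let $\Phi$ be the standard normal distribution function.

**Lemma 2.** *(a) There are smooth probability densities $m(z,\cdot)$, compactly supported in $\Gamma_{2u}$, with $|L^*m|\le C\varepsilon^5m+Ce^{-c/\varepsilon}$. On $\Gamma_u$,*
$$m=\varepsilon^{-d/2}\alpha\, e^{-V/\varepsilon}(1+O(\varepsilon)),\qquad\varepsilon\nabla\log m=-\nabla V+O(\varepsilon).$$

*(b) On $\overline N_R$ there is a function $q=\Phi(\ell_\varepsilon/\sqrt\varepsilon)$, with $\ell_\varepsilon=\ell+O(\varepsilon)$, such that $|Lq|\le C\varepsilon^4q$. On compact subsets of $\{\ell<0\}$,*
$$q=\sqrt\varepsilon\,\beta\, e^{-W/\varepsilon}(1+O(\varepsilon)),\qquad(\partial_t+b^-\cdot\nabla)\beta=(a:\nabla^2W)\beta. \tag{10}$$

*Proof.* (a) For $\tilde m=e^{-V/\varepsilon+w}$, equation (2) gives
$$L^*\tilde m/\tilde m=-(\partial_t+b^+\cdot\nabla)w-F+\varepsilon e^{-w}\partial_{ij}(a_{ij}e^w).$$
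Take $w=\sum_{n=0}^4\varepsilon^nw_n$. The coefficient of $\varepsilon^n$ is $-(\partial_t+b^+\cdot\nabla)w_n+f_n$, where $f_0=-F$ and $f_n$ depends only on $w_0,\dots,w_{n-1}$. Set
$$w_n(z,x)=\int_{-\infty}^0\big[f_n(z_t,x_t^+)-f_n(z_t,\gamma(z_t))\big]dt .$$
The integrand and all its derivatives decay exponentially, so $w_n$ is smooth. Now $L^*\tilde m/\tilde m$ is a function of $z$ alone, up to $O(\varepsilon^5)$.

Multiply $\tilde m$ by a cutoff that equals $1$ on $\Gamma_u$ and is supported in $\Gamma_{2u}$, and normalize in $x$. The result $m$ satisfies $L^*m=(e_\varepsilon(z)+O(\varepsilon^5))m+O(e^{-c/\varepsilon})$ for some function $e_\varepsilon$. Since $\int L^*m\,dx=0$, we get $e_\varepsilon=O(\varepsilon^5)$. Laplace's method for the normalization gives the amplitude $\alpha$.

(b) We have
$$Lq=\varepsilon^{-1/2}\Phi'(\ell_\varepsilon/\sqrt\varepsilon)\big[L\ell_\varepsilon-\ell_\varepsilon|\nabla\ell_\varepsilon|_a^2\big].$$
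Take $\ell_\varepsilon=\ell+\sum_{n=1}^4\varepsilon^n\ell_n$. The term of order zero in the bracket vanishes by (7). The coefficient of $\varepsilon^n$ is $(\partial_t+b^-\cdot\nabla-|\nabla\ell|_a^2)\ell_n+g_n$, where $g_1=a:\nabla^2\ell$ and $g_n$ depends only on earlier terms. It vanishes for
$$\ell_n=\int_0^\infty \exp\Big(-\int_0^t|\nabla\ell|_a^2(z_s,x^-_s)\,ds\Big)g_n(z_t,x_t^-)\,dt,$$
which is smooth for the same reason as $w_n$. The bracket is then $O(\varepsilon^5)$. Since $\Phi'(y)\le C(1+|y|)\Phi(y)$, we get $|Lq|\le C\varepsilon^4q$.

The Gaussian tail expansion gives the first formula in (10) with amplitude
$$\beta=e^{-\ell\ell_1}\big/\big(\sqrt{2\pi}\,|\ell|\big). \tag{11}$$
Along $b^-$ we have $\dot\ell=-\ell|\nabla\ell|_a^2$ and $\dot\ell_1=\ell_1|\nabla\ell|_a^2-a:\nabla^2\ell$. Hence (11) satisfies the transport equation in (10). It therefore agrees with the definition of $\beta$ in Section 2. ∎

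**Lemma 3.** *There are $\rho_1\in(0,R)$ and compact sets $O^\pm\subset\partial N_R\cap\{\pm\ell>0\}$ with the following properties.*

1. *Solutions from $O^-$ enter $\Gamma_u$ without meeting $\partial\mathcal D$.*
2. *Solutions from $O^+$, and from $N_{\rho_1}\cap\{\ell>0\}$, leave $\overline{\mathcal D}$.*
3. *Started in $N_{\rho_1}$, the process leaves $N_R$ through $O^+\cup O^-$ before time $\varepsilon^{-3}$, up to negligible probability.*

*Proof.* At $\omega=\omega_0$, the points of $\partial N_R$ whose backward solutions stay in $\overline N_R$ form a compact subset of the unstable branches. Let $O^\pm$ be small compact neighbourhoods, in $\partial N_R$, of its two parts. By (H2), solutions from them behave as stated. Put $O=O^+\cup O^-$.

By compactness, after shrinking $I$, there is $T_1$ such that any solution that spends time $T_1$ in $\overline N_R$ and ends on $\partial N_R$ ends in the relative interior of $O$. Choose $\rho_1$ so that solutions from $N_{\rho_1}$ stay in $N_{R/2}$ for time $T_1$. By (7), those with $\ell>0$ eventually leave $N_R$, and they do so through $O^+$. This proves 2.

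Let $\zeta$ be the exit time of $X$ from $N_R$. By (LD), the event $\{\zeta\le T_1\}$ has negligible probability. By (LD) and the Markov property at time $n$, so does the event $\{\zeta\in[n+T_1,n+T_1+1],\ X_\zeta\notin O\}$, uniformly in $n$. Sum over integers $0\le n\le\varepsilon^{-3}$. Finally, (9) gives $\mathbb E\zeta\le C/\varepsilon$ from every point of $N_R$. The Markov property then gives $\mathbb P(\zeta>\varepsilon^{-3})\le e^{-c/\varepsilon^2}$. ∎

## 4. The process conditioned on survival

Write $Q(t)=\mathbb P(\tau>t)$, $m_t(g)=\int g(x)\,m(z_t,x)\,dx$ and $T_\varepsilon=\varepsilon^{-3}$.

**Lemma 4.** *For starting points in $\mathcal X$, the probability $1-Q(3T_\varepsilon)$ is negligible. There is $c_0>0$ such that, for all $t\ge3T_\varepsilon$ and all bounded measurable $g\ge0$,*
$$\mathbb E[g(X_t)\mid\tau>t]=(1+O(\varepsilon^2))\,m_t(g)+O(e^{-c_0/\varepsilon})\|g\|_\infty .$$

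*Proof.* Assume $0\le g\le1$.

*Step 1: confinement.* On $\Gamma_{4u}$ the function $\Psi=e^{V/(2\varepsilon)}$ satisfies
$$L\Psi=\Psi\Big(-\frac{|\nabla V|_a^2}{4\varepsilon}+\frac12a:\nabla^2V\Big)\le C-\Psi,$$
because $|\nabla V|_a^2\ge cV$. Let $\zeta$ be the exit time from $\Gamma_{4u}$. For starting points in $\Gamma_{2u}$, Itô's formula gives
$$\mathbb P(\zeta\le t)\le(e^{u/\varepsilon}+Ct)e^{-2u/\varepsilon},\qquad\mathbb E[\Psi(X_t);\zeta>t]\le e^{u/\varepsilon-t}+C. \tag{12}$$
With (LD), the first bound proves the first assertion of the lemma.

*Step 2: mixing in the well.* Start in $\Gamma_{2u}$. By (12), at time $u/\varepsilon$ the process is alive and within $C\sqrt\varepsilon$ of $\gamma$ with probability at least $1/2$. On bounded sets, $(X-\gamma)/\sqrt\varepsilon$ has bounded drift and uniformly elliptic diffusion, uniformly in $\varepsilon$. By the Harnack inequality, the killed laws at time $u/\varepsilon+1$ from any two points of $\Gamma_{2u}$ over the same $z$ have a common part of mass at least $c$. By (12), each gives $\Gamma_{2u}$ mass $1-O(e^{-c/\varepsilon})$.

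Let $t\in[T_\varepsilon,3T_\varepsilon]$, and let $y(s,x)$ be the expectation of $g(X_t)\mathbf 1_{\tau>t}$ for the process started at $x$ at time $s$. We have shown that
$$\operatorname{osc}_{\Gamma_{2u}}y(s,\cdot)\le(1-c)\operatorname{osc}_{\Gamma_{2u}}y(s+u/\varepsilon+1,\cdot)+O(e^{-c/\varepsilon}).$$
By iteration, the oscillation of $y(0,\cdot)$ on $\Gamma_{2u}$ is negligible.

Since $Ly=0$, we have $\frac d{ds}\int ym\,dx=-\int yL^*m\,dx$. Lemma 2(a) and Gronwall's inequality now give, for every starting point in $\Gamma_{2u}$,
$$\mathbb E[g(X_t);\tau>t]=(1+O(\varepsilon^2))\,m_t(g)+O(e^{-c/\varepsilon}). \tag{13}$$

*Step 3: arbitrary starting points.* By (H2) and compactness, after shrinking $I$, every solution from $\overline{\mathcal D}$ enters $\Gamma_u\cup N_{\rho_1}$ or leaves $\overline{\mathcal D}$ within a bounded time. By (LD) and Lemma 3, from any point of $\mathcal D$ the process is killed or reaches $\overline\Gamma_u$ by time $2T_\varepsilon$, up to negligible probability.

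Apply (12) and (13) at that entrance time. For every starting point in $\mathcal D$ we obtain
$$\mathbb E[g(X_{3T_\varepsilon});\tau>3T_\varepsilon]=(1+O(\varepsilon^2))\,\mathbb P(\tau>3T_\varepsilon)\,m_{3T_\varepsilon}(g)+O(e^{-c/\varepsilon}).$$
The Markov property at time $t-3T_\varepsilon$ then gives
$$\mathbb E[g(X_t);\tau>t]=(1+O(\varepsilon^2))\,Q(t)\,m_t(g)+O(e^{-c/\varepsilon})\,Q(t-3T_\varepsilon). \tag{14}$$

*Step 4: survival probabilities.* Put $t_n=3nT_\varepsilon$. We claim that $Q(t_n)\ge Q(t_{n-1})/2$ for all $n\geq1$. The case $n=1$ is Step 1. Suppose the claim holds for $n$, and apply (14) to the indicator of the complement of $\Gamma_{2u}$. Given $\tau>t_n$, the process lies in $\Gamma_{2u}$ at time $t_n$ up to negligible probability. Then (12) gives the claim for $n+1$.

Hence $Q(t-3T_\varepsilon)\le4Q(t)$, and (14) proves the lemma. ∎

From now on fix $0<v<\min(u,c_0)$, and put $\mathcal K=\overline{\mathcal D}\setminus\Gamma_{v/2}$.

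## 5. Instantons

By (H2), at $\omega=\omega_0$ the only entire solutions in $\mathcal K$ are the saddles. An *escape path* from $(z,x)$ is a path in $\mathcal K$ that starts at $x$ at time $0$, and either ends on $\partial\mathcal D$ or converges to a saddle.

**Lemma 5.** *Let $\omega=\omega_0$ throughout.*

*(a) Let $(z_n,x_n)\to(z,x)\in\Sigma$, and let $\varphi^n$ be escape paths from $(z_n,x_n)$ with $\limsup S(\varphi^n)\le\Delta(z)-v$. Then a subsequence converges, locally uniformly on $[0,\infty)$, to an instanton through $(z,x)$.*

*(b) Instantons exist for every $z$. The set $\mathcal I$ is compact, and exactly one instanton passes through each of its points.*

*(c) An instanton meets neither $\partial\mathcal D$ nor a saddle at any finite time. For large times it follows $b^-$ and lies in $\{\ell<0\}$.*

*Proof.* (a) Extend the finite paths by solutions. A subsequence converges locally uniformly to a path $\varphi$ with $S(\varphi)\le\Delta(z)-v$. For $t\le0$ let $\varphi$ be the $b^+$-trajectory through $(z,x)$, which has action $v$ by (8).

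By (H3), $\varphi$ does not meet $\partial\mathcal D$. So the durations of the $\varphi^n$ tend to infinity, and $\varphi_t\in\mathcal K$ for $t\ge0$. Since $S(\varphi)<\infty$, all limits of forward time shifts of $\varphi$ are entire solutions in $\mathcal K$. Thus $\varphi$ converges to a saddle, and it is an instanton.

(b) By (H3), $\Delta(z)<\infty$. Take a minimizing sequence, and shift time so that the last visit to $\Sigma$ is at time $0$. This moves $z$ within its compact orbit, on which $\Delta$ is constant. By (8) the part before time $0$ costs at least $v$. So (a) gives existence.

By (8), any path from $\gamma$ to a point of $\Gamma_{4u}$ costs at least the value of $V$ there, with equality only for the $b^+$-trajectory. So an instanton follows $b^+$ until it leaves $\Gamma_{4u}$, and never returns. It avoids $\partial\mathcal D$ by (H3), so it solves Hamilton's equations. Its momentum on $\Sigma$ is $\nabla V$, which gives uniqueness.

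The function $\Delta$ is upper semicontinuous. For $\omega_0>0$ it is constant. For $\omega_0=0$, modify an instanton, at arbitrarily small cost, so that it coincides with $\gamma$ and $s_j$ for large $|t|$, and then perturb $\theta$. Now (a) shows that $\mathcal I$ is closed.

(c) The momentum never vanishes, since $\{p=0\}$ is invariant and $\nabla V\ne0$ on $\Sigma$. So every tail has positive action, and by minimality no saddle is reached in finite time. By (8) and minimality the tail follows $b^-$. There $p=-\ell\nabla\ell$, so $\ell\ne0$. If $\ell>0$, we could switch to the solution at a late time and reach $\partial\mathcal D$, by Lemma 3. This contradicts (H3). ∎

**Lemma 6.** *Let $\varphi$ be an instanton for $z$. The functions $V,W$ continue along characteristics to smooth solutions of (2) near any compact arc $\{(t,\varphi_t)\}$. The continuations depend smoothly on the initial parameter $z'\in Z$ near $z$. For $z'=z$ we have $V+W\ge\Delta(z)$, with equality along $\varphi$.*

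*Proof.* This is Jacobi's argument. Flow the Hamiltonian stable manifold $p=-\nabla W$ backward from a late time $T$. Suppose that at some time $t_1$ its tangent space along the instanton contains a vector $(0,\eta)$ with $\eta\neq0$. The resulting Jacobi field satisfies
$$\xi(t_1)=0,\qquad\dot\xi(t_1)\neq0,\qquad\eta(T)=-\nabla^2W\,\xi(T).$$

The instanton minimizes $S_{[t_1-1,T]}(\psi)+W(\psi_T)$ among nearby paths with the same initial point, so the second variation is nonnegative. Integration by parts shows that it vanishes on $\xi\mathbf 1_{[t_1,T]}$. This field therefore solves the Jacobi equation on all of $[t_1-1,T]$ and is $C^1$. That contradicts $\dot\xi(t_1)\neq0$.

So the manifold remains a graph over $x$ near the arc, and the inverse function theorem continues $W$, with smooth dependence on $z'$. The same argument, with initial cost $V$ and a fixed final point, continues $V$. By (8), $V+W$ at a point is the action of the $b^+$-trajectory to that point followed by the $b^-$-trajectory from it. This gives the last assertion. ∎

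The amplitudes $\alpha,\beta$ are thus defined, smooth and positive along instantons, and the transport equation in (10) persists. On $\mathcal I$ we have $\nabla W=-\nabla V$. So the integrand in (3) is positive if $\mathcal N$ is small.

## 6. The committor

Let $\mathcal E$ be the event that $X$ leaves $\mathcal D$ before hitting $\overline\Gamma_{v/2}$, and let $h(z,x)=\mathbb P_{z,x}(\mathcal E)$. Then $Lh=0$ in the interior of $\mathcal K$, and $h$ is continuous up to $\partial\mathcal D$, where it equals $1$.

**Lemma 7.** *There is $\rho_0>0$ such that $h=(1+O(\varepsilon))\,q$ on $N_{\rho_0}$.*

*Proof.* By Lemma 3 and (LD), $1-h$ is negligible on $O^+$ and $h$ is negligible on $O^-$. The same holds for $q$.

Start in $N_{\rho_1}$. Let $\zeta$ be the minimum of $\varepsilon^{-3}$ and the exit time from $N_R$. Lemma 3 and the bound $|Lq|\le C\varepsilon^4q$ give
$$h=\mathbb E\,h(X_\zeta)=\mathbb E\,q(X_\zeta)+O(e^{-c/\varepsilon})=(1+O(\varepsilon))\,q+O(e^{-c/\varepsilon}).$$
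Choose $\rho_0<\rho_1$ so small that $q\ge e^{-c/(2\varepsilon)}$ on $N_{\rho_0}$. ∎

For an instanton $\varphi$ with $\varphi_0\in\Sigma$, a *tube* is a set $\{(t,y):0\le t\le T,\ |y-\varphi_t|\le\delta\}$ that lies in the interior of $\mathcal K$ and misses the saddles. By Lemma 5, any $T$ is possible if $\delta$ is small. The *side* of the tube is the part where $|y-\varphi_t|=\delta$.

**Lemma 8.** *Let $(z,x)\in\Sigma$ with $\omega=\omega_0$. If $(z,x)\notin\mathcal I$, put $\mathcal E'=\mathcal E$. Otherwise fix a tube around its instanton, and let $\mathcal E'$ be the event that $\mathcal E$ occurs and $X$ touches the side. Then there is $c>0$ such that, for $(z',x')$ near $(z,x)$ and small $\varepsilon$,*
$$\mathbb P_{z',x'}(\mathcal E')\le e^{-(\Delta(z)-v+c)/\varepsilon}.$$

*Proof.* Otherwise there are $(z_n,x_n)\to(z,x)$ and $\varepsilon_n\to0$ with $\liminf\varepsilon_n\log\mathbb P_{z_n,x_n}(\mathcal E')\ge-(\Delta(z)-v)$.

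Fix a small $\rho$, such that $\overline N_\rho$ misses the tube if there is one. At $\omega=\omega_0$ the compact set $\mathcal K\setminus N_\rho$ contains no entire solution. By compactness, staying in it for a certain fixed time costs a positive action. So there is $T'$ such that staying in it for time $T'$ costs more than $\Delta(z)+1$.

On $\mathcal E'$ one of two things happens:

- $X$ stays in $\mathcal K\setminus N_\rho$ up to time $T'$.
- $X$ reaches $\overline N_\rho\cup\partial\mathcal D$ by time $T'$ without leaving $\mathcal K$, after touching the side of the tube if there is one.

Both conditions define closed sets of pairs (parameter, path). By (LD) there is a path of the second kind from $(z,x)$ with action at most $\Delta(z)-v$. If it ends in $\overline N_\rho$, continue it along $b^-$, at cost $W\le C\rho^2$.

Let $\rho\to0$. Lemma 5(a) gives an instanton through $(z,x)$, which touches the side of the tube if there is one. This contradicts either $(z,x)\notin\mathcal I$ or the uniqueness in Lemma 5(b). ∎

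**Lemma 9.** *On a neighbourhood of $\mathcal I$ in $Z\times\mathbb R^d$,*
$$h=\sqrt\varepsilon\,\beta\,e^{-W/\varepsilon}(1+O(\varepsilon)),\qquad\varepsilon\nabla\log h=-\nabla W+O(\varepsilon).$$

*Proof.* Let $(z,x)\in\mathcal I$, with instanton $\varphi$. By Lemmas 5 and 6, choose a tube on which $W$ is defined and whose end lies in $N_{\rho_0}\cap\{\ell<0\}$. In the tube put $\tilde h=\sqrt\varepsilon\,\beta e^{-W/\varepsilon}$. By (2) and (10),
$$L\tilde h=\varepsilon\,(a:\nabla^2\beta)\,\tilde h/\beta=O(\varepsilon)\tilde h .$$
At time $T$ we have $h=(1+O(\varepsilon))\tilde h$, by Lemmas 2(b) and 7.

Start at $(z',x')$ near $(z,x)$, and let $\zeta$ be the hitting time of the side. Optional stopping at $\zeta\wedge T$, applied to $h$ and to $\tilde h$, gives
$$h=(1+O(\varepsilon))\tilde h+O\big(\mathbb E[(h+\tilde h)(\zeta,X_\zeta);\ \zeta\le T]\big). \tag{15}$$

The term with $h$ is $\mathbb P(\mathcal E')$, which Lemma 8 bounds. For the term with $\tilde h$, let $\psi$ be a path in the tube from $(z,x)$ to the side. By (8),
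$$S(\psi)+W(\text{endpoint})=\Delta(z)-v+\tfrac14\int|\dot\psi-b^-|_{a^{-1}}^2\,dt\ \ge\ \Delta(z)-v+2c .$$
The inequality follows from Gronwall's lemma, since the $b^-$-trajectory from $(z,x)$ is $\varphi$ itself. By (LD) and Varadhan's upper bound, this term too is at most $e^{-(\Delta(z)-v+c)/\varepsilon}$ near $(z,x)$.

On a smaller neighbourhood, $W\le\Delta(z)-v+c/2$. There (15) gives the first formula. Since that formula determines $W$ and $\beta$, the continuations from different points of $\mathcal I$ agree where these neighbourhoods overlap. Finitely many of them cover $\mathcal I$.

Finally, $f=h/\tilde h-1$ is $O(\varepsilon)$ and solves
$$\big(\partial_t+(b+2\varepsilon a\nabla\log\tilde h)\cdot\nabla+\varepsilon a:\nabla^2\big)f=O(\varepsilon).$$
By (G), $\varepsilon\nabla f=O(\varepsilon)$ on a slightly smaller neighbourhood. This gives the second formula. ∎

## 7. Proof of Theorem 1

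Take $\mathcal N$ so small that Lemma 9 holds, and $-\nabla V\cdot a\nabla W\ge c$, on a neighbourhood of $\overline{\mathcal N}$.

Let $\chi_0$ be smooth and nondecreasing, with $\chi_0=0$ on $(-\infty,0]$ and $\chi_0=1$ on $[1,\infty)$. Put $\chi=\chi_0((V-v)/\varepsilon^2)$, extended by $1$ outside $\Gamma_u$, and let $f=\chi h$. Then $f=1$ on $\partial\mathcal D$, and
$$Lf=hL\chi+2\varepsilon\nabla\chi\cdot a\nabla h$$
is supported in the layer $\{v\le V\le v+\varepsilon^2\}$.

Let $G(t)=\mathbb E[1-f(z_t,X_t);\tau>t]$. By Itô's formula, $G'(t)=-\mathbb E[Lf(z_t,X_t);\tau>t]$. Let $t\ge3T_\varepsilon$. Since $m_t(f)$ is negligible, Lemma 4 gives
$$G(t)=Q(t)\,(1+O(e^{-c/\varepsilon})). \tag{16}$$
Applied to the positive and negative parts of $Lf$, it also gives
$$-\frac{G'(t)}{Q(t)}=m_t(Lf)+O(\varepsilon^2)\,m_t(|Lf|)+O(e^{-c_0/\varepsilon})\,\|Lf(z_t,\cdot)\|_\infty. \tag{17}$$

Fix $z^0$ with frequency $\omega_0$, and write $\Delta^0=\Delta(z^0)$. We estimate (17) for $z_t$ in a small neighbourhood of $z^0$. Call a term a *remainder* if it is $O(e^{-(\Delta^0+c)/\varepsilon})$ there, for some $c>0$.

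*The first term.* Integrating $\varepsilon mh\,a:\nabla^2\chi$ by parts gives
$$m_t(Lf)=\int\varepsilon^{-2}\chi_0'\Big(\frac{V-v}{\varepsilon^2}\Big)\,mh\,\Big[\partial_tV+\nabla V\cdot\big(b+\varepsilon a\nabla\log h-\varepsilon a\nabla\log m-\varepsilon\operatorname{div}a\big)\Big]dx .$$
Split the integral with a fixed smooth cutoff that is supported in $\mathcal N$ and equals $1$ near $\mathcal I$.

On the part away from $\mathcal I$, Lemma 8, (G) and a finite cover give $h+\varepsilon|\nabla h|\le Ce^{-(\Delta^0-v+c)/\varepsilon}$. In the layer, $m\le C\varepsilon^{-d/2}e^{-v/\varepsilon}$. So this part is a remainder. The corresponding part of (3) is also a remainder, because its integrand, including the power of $\varepsilon$, is comparable to $mh$.

In $\mathcal N$, the bracket equals $-\nabla V\cdot a\nabla W+O(\varepsilon)$, by (2) and Lemmas 2 and 9. Across the layer, $e^{-(V+W)/\varepsilon}$ changes by a factor $1+O(\varepsilon)$. The coarea formula therefore gives
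$$m_t(Lf)=(1+O(\varepsilon))\,r_\varepsilon(z_t)+\text{remainder}.$$

*The second term.* We have $|Lf|\le C\varepsilon^{-3}(h+\varepsilon|\nabla h|)$, and the layer has width $O(\varepsilon^2)$. So $\varepsilon^2m_t(|Lf|)\le C\varepsilon\, r_\varepsilon(z_t)+\text{remainder}$.

*The third term.* At points of $\mathcal I$ over $z^0$ we have $W=\Delta^0-v$. So for any $\delta>0$, Lemmas 8 and 9 give $\|Lf(z_t,\cdot)\|_\infty\le e^{-(\Delta^0-v-\delta)/\varepsilon}$ if $z_t$ is close enough to $z^0$. Since $v<c_0$, the third term is a remainder.

Altogether, for $t\ge3T_\varepsilon$ and $z_t$ near $z^0$,
$$-G'(t)/G(t)=(1+O(\varepsilon))\,r_\varepsilon(z_t)+O(e^{-(\Delta^0+c)/\varepsilon}). \tag{18}$$
If $\mathcal I$ has a point over $z^0$, then (3) shows that, for each $\delta>0$ and small $\varepsilon$,
$$r_\varepsilon(z)\ge e^{-(\Delta^0+\delta)/\varepsilon}\quad\text{for }z\text{ near }z^0. \tag{19}$$
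Also $r_\varepsilon$ is negligible, since $V+W\ge v$ in (3).

*Case $\omega_0=0$.* By Lemma 5, $\mathcal I$ has a point over every $z^0$. So (19) absorbs the remainder in (18) into $O(\varepsilon)r_\varepsilon$. Cover $\mathbb T\times\{0\}$ by finitely many such neighbourhoods and shrink $I$. Then $-G'/G=(1+O(\varepsilon))r_\varepsilon(z_t)$ for all $t\ge3T_\varepsilon$.

*Case $\omega_0>0$.* Now $\Delta$ is constant. By a finite cover, (18) holds on all of $Z$ after shrinking $I$. Let $\bar r_\varepsilon=\int_{\mathbb T}r_\varepsilon\,d\theta$. By (19) at one point of $\mathcal I$, after shrinking $I$ again, the remainder is $O(\varepsilon)\bar r_\varepsilon$. By periodicity,
$$\Big|\int_0^tr_\varepsilon(z_s)\,ds-t\,\bar r_\varepsilon\Big|\le\bar r_\varepsilon/\omega, \tag{20}$$
and the right side is negligible. So the time integral of the remainder is $O(\varepsilon)\int_0^tr_\varepsilon(z_s)\,ds$ plus a negligible term.

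In both cases, integrate from $3T_\varepsilon$ to $t$ and use (16). On $[0,3T_\varepsilon]$, both $1-Q$ and $\int r_\varepsilon$ are negligible. This proves Theorem 1. ∎

## 8. Evaluating the rate

Integrating Theorem 1 in $t$ gives $\mathbb E\tau=(1+O(\varepsilon))/r_\varepsilon$ when $\omega=0$. For $\omega>0$ with $\bar r_\varepsilon\le\omega$, the same integration and (20) give
$$\mathbb E\tau=\big(1+O(\varepsilon+\bar r_\varepsilon/\omega)\big)/\bar r_\varepsilon. \tag{21}$$

Put $\bar b=b+a\nabla(V-W)$. From (2),
$$(\partial_t+\bar b\cdot\nabla)(V+W)=0,\qquad(\partial_t+\bar b\cdot\nabla)V=-\nabla V\cdot a\nabla W. \tag{22}$$
Along an instanton, Lemma 6 gives $\nabla(V+W)=0$, $M\ge0$ and $\dot\varphi=\bar b$.

### Proof of Theorem 2

Differentiating $\nabla(V+W)(\varphi_t)=0$ gives $M\dot\varphi=0$. So the adjugate matrix has the form $\operatorname{adj}M=J\,\dot\varphi\dot\varphi^\top$, with $J>0$ exactly when $M$ has rank $d-1$.

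Let $Y_t$ be the linearized flow of $\bar b$ along $\varphi$. By (22), $Y_t^\top M_tY_t$ is constant. Also $\dot\varphi_t=Y_t\dot\varphi_0$. Hence the rank of $M$ is constant and $J_t=J_0(\det Y_t)^{-2}$.

At $\gamma$, the matrix $P=\nabla^2V$ satisfies $P\,Db+(Db)^\top P+2PaP=0$. Multiplying by $P^{-1}$ and taking the trace gives $F(\gamma)=0$. Therefore, along $\varphi$,
$$\tfrac d{dt}\log(\alpha\beta)=-F+a:\nabla^2W=-\operatorname{div}\bar b=-\tfrac d{dt}\log\det Y_t .$$
So $\alpha\beta/\sqrt J$ is constant along a nondegenerate instanton.

Let $n=\nabla V/|\nabla V|$ at the point where $\varphi$ crosses $\Sigma$. The Hessian of $(V+W)|_\Sigma$ there has determinant $n\cdot(\operatorname{adj}M)n=J(n\cdot\dot\varphi)^2$. By (22), the weight $-\nabla V\cdot a\nabla W/|\nabla V|$ equals $n\cdot\dot\varphi>0$. Nondegenerate instantons therefore give isolated points of the compact set $\mathcal I$. Laplace's method in (3) gives the asserted sum, with
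$$K_\varphi=(2\pi)^{(d-1)/2}\alpha\beta/\sqrt J .$$

We evaluate this constant as $t\to\infty$. Near the saddle, $\nabla^2V+\ell\nabla^2\ell=M-\nabla\ell\,\nabla\ell^\top$. Since $\det M=0$,
$$\det(\nabla^2V+\ell\nabla^2\ell)=-J\,(\nabla\ell\cdot\dot\varphi)^2=-J\,\ell^2|\nabla\ell|_a^4. \tag{23}$$
Differentiating (7) at the saddle gives $(Db)^\top\nabla\ell=|\nabla\ell|_a^2\nabla\ell$, so $|\nabla\ell|_a^2=\lambda$ there. By (11), $\beta|\ell|\to(2\pi)^{-1/2}$. Inserting these facts and the definition of $\alpha$ gives (4).

Suppose $\nabla^2V(\varphi_t)\to H_\star$ with $H_\star$ invertible. Since $\ell(\varphi_t)\to0$, (23) shows that $J>0$, so the instanton is nondegenerate. Then (4) shows that the improper integral of $F$ converges, and (5) follows. ∎

### Proof of Theorem 3

(a) The first assertion is (21). Since $d\theta=\omega\,dt$, (22) gives
$$\bar r_\varepsilon=\omega\,\varepsilon^{\frac{1-d}2}\iint_{\mathcal N}\alpha\beta\,e^{-(V+W)/\varepsilon}\,(\partial_tV+\bar b\cdot\nabla V)\,\frac{dA\,dt}{|\nabla V|}.$$
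The measure $(\partial_tV+\bar b\cdot\nabla V)\,dA\,dt/|\nabla V|$ is the flux of the space-time field $(1,\bar b)$ through $\Sigma$.

Near a point of $\mathcal I$, project $\Sigma$ along this field onto the time slice through that point. The projection preserves $V+W$, by (22). It carries the flux to a smooth density that equals $1$ at the point. If $M$ is invertible, the point is therefore isolated in $\mathcal I$, and Laplace's method in $\mathbb R^d$ gives the factor $(2\pi\varepsilon)^{d/2}/\sqrt{\det M}$.

(b) Stable and unstable manifolds of hyperbolic equilibria and periodic orbits of analytic systems are analytic. Hence so are $V$, $W$ and $\Sigma$ at $\omega=\omega_0$.

Up to a power of $\varepsilon$ and a negligible error, $e^{\Delta/\varepsilon}\bar r_\varepsilon$ is then a Laplace integral with analytic phase $V+W-\Delta\ge0$. Its amplitude is smooth, compactly supported, nonnegative, and positive on $\mathcal I$. By resolution of singularities, such an integral has an asymptotic expansion in terms $\varepsilon^{\nu'}|\log\varepsilon|^n$, with $\nu'$ rational and $n\ge0$ an integer [AGV, Ch. 7].

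The phase vanishes at least quadratically at a point of $\mathcal I$, so the integral is at least $c\varepsilon^{d/2}$. The expansion thus has a first nonzero term, and its coefficient is positive. Taking reciprocals proves (b). ∎

### Proof of Theorem 4

For small $\mathcal N$ and $\omega$, the function $V+W$ has a unique minimum on $\Sigma_z\cap\mathcal N$. It is nondegenerate, and its value $\Delta(\theta,\omega)$ is smooth. Laplace's method gives
$$r_\varepsilon=K(\theta)\,(1+O(\varepsilon+\omega))\,e^{-\Delta(\theta,\omega)/\varepsilon}.$$
Since $\nabla(V+W)=0$ on the instanton, $\partial_\omega\Delta(\theta,0)=\partial_\omega(V+W)(\varphi_0)$.

Differentiate $\omega\partial_\theta V+H(\theta,x,\nabla V)=0$ in $\omega$ and in $\theta$, at $\omega=0$. Along $\varphi$ this gives
$$\tfrac d{dt}\partial_\omega V=-\partial_\theta V,\qquad\tfrac d{dt}\partial_\theta V=-\partial_\theta H .$$
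The same equations hold for $-W$. These derivatives of $V$ decay exponentially as $t\to-\infty$, and those of $W$ as $t\to+\infty$, because $V$ and $W$ vanish to second order on $\gamma$ and $s_j$. Integrating twice,
$$\partial_\omega V(\varphi_0)=-\int_{-\infty}^0t\,\partial_\theta H\,dt,\qquad\partial_\omega W(\varphi_0)=-\int_0^\infty t\,\partial_\theta H\,dt .$$
This proves (6).

Part (a) follows from (6) and (21). So does the limit in (b), because the probability density $r^0_\varepsilon/\bar r^0_\varepsilon$ concentrates at $\theta_*$.

For the example take $d=1$, $a=1$ and $b=-\partial_xU$, where
$$U(\theta,x)=(2-\cos2\pi\theta)\Big(\frac{x^4}4-\frac{x^2}2\Big)+\delta\sin(2\pi\theta)\,g(x).$$
Here $g\ge0$ is a nonzero smooth function with compact support in $(-1,0)$, and $\delta>0$ is small. For the transition from $-1$ we have $\Delta(\theta)=(2-\cos2\pi\theta)/4$, so $\theta_*=0$. At this phase $p=\dot\varphi$ and $\partial_\theta H=-2\pi\delta\frac d{dt}g(\varphi_t)$. Hence
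$$\Delta_1(0)=-2\pi\delta\int_{\mathbb R}g(\varphi_t)\,dt\neq0 .$$

For (c), let $\theta_\varepsilon$ be the threshold for $\omega\tau$ in the statement. By (6) and Laplace's method at an endpoint,
$$\int_0^{\theta_\varepsilon/\omega}r_\varepsilon(z_s)\,ds\sim\int_0^{\theta_\varepsilon}K(\theta)\,e^{(\mu-\Delta(\theta))/\varepsilon}\,d\theta\sim\frac{\varepsilon K(\theta_\mu)}{\varsigma}\,e^{\varsigma(\theta_\varepsilon-\theta_\mu)/\varepsilon}=e^y .$$
Here we used $(\theta_\varepsilon-\theta_\mu)^2/\varepsilon\to0$. Theorem 1 completes the proof. ∎
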